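# Almost global existence for the Whitham equation with small localized data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that smooth localized data of size $\varepsilon$ generate solutions of the Whitham equation which remain smooth up to time $\varepsilon^{-N}$, for every $N$. Nothing is assumed on the mass or on the frequency content of the data, so the KdV dynamics of long waves and the Benjamin–Feir unstable frequencies are both present. The proof combines two methods. An iterated interaction Morawetz estimate turns the modulationally stable frequencies into a barrier which isolates the KdV front. A vector field estimate with a moving boundary then gives the linear rate of decay behind this front.

## 1 Introduction

### 1.1 Motivations

The Whitham equation [20],
$$\partial_t u+\mathrm F_\mu[\partial_x u]+\frac{3\varepsilon}{2}u\partial_xu=0,\qquad \mathrm F_\mu=\sqrt{\frac{\tanh(\sqrt\mu|D|)}{\sqrt\mu|D|}},\tag{1.1}$$
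couples the exact dispersion of gravity waves with the nonlinearity of the Korteweg–de Vries equation (KdV). Emerald [4] justified it from the water waves equations in the shallow water regime, for times of order $1/\varepsilon$. Its dispersion is weak enough to let steep waves break (Hur [8], Saut & Wang [17]).

The complementary question is whether small waves break. The simulations of Klein *et al.* [14] suggest that small localized ones do not, but the known lifespans are short. Ehrnström & Wang [3] obtained $\varepsilon^{-2}$ for $\mu=1$, and Pilod *et al.* [15] obtained $\varepsilon^{-1}(\mu/\varepsilon)^{1/4-}$. Neither result needs localization. Global existence is known for related equations with a cubic nonlinearity [18].

There are two obstacles to a long lifespan.

* Long waves gather near the line $x=t$, where they follow KdV. For KdV itself, linear decay holds up to time $\varepsilon^{-3}$ and no longer, because solitons appear (Ifrim, Koch & Tataru [10]). Arguments based on uniform decay, as used in deep water since Wu [21], therefore stop at that time.
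* Ifrim & Tataru [11, 13] obtain global solutions without decay for defocusing cubic equations. In the focusing case their method gives the time $\varepsilon^{-8}$ [12]. The Whitham equation is focusing at all wave numbers larger than about $1.146$ (Hur & Johnson [9]).

These obstacles occur at different frequencies, with a defocusing band in between. We use this band as a barrier. There the Morawetz inequality bounds the interactions at one frequency by a small multiple of those at its neighbours. Iterating it shows that almost nothing passes from the front to the focusing range, whatever happens inside the front. The focusing range can then be treated by decay.

Several tools are borrowed. The density–flux identities and their use in interaction Morawetz estimates follow Ifrim & Tataru [11, 13], who build on [2, 16]. The normal form goes back to Shatah [19], and the vector field is used as in Hayashi & Naumkin [5]. The last section combines the modified energy of [7, 3] with Alinhac's ghost weight [1]. The new ingredients are the iteration across the barrier, its phase space version, and the moving boundary that joins it to the decay estimate.

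### 1.2 Main results

After rescaling, (1.1) becomes
$$Pu+\partial_x(u^2)=0,\qquad P=\partial_t+i\omega(D),\qquad \omega(\xi)=\xi\sqrt{\tanh\xi/\xi}.\tag{1.2}$$
Solutions are real valued. We write $v=\omega'$ for the group velocity and $|\cdot|_2$ for the $L^2$ norm.

**Theorem 1.1.** *Let $N\in\mathbb N^*$, $\alpha\ge0$, $y_0\in(0,1)$ and $\nu>0$. There exist $s\in\mathbb N$ and $\theta,\varepsilon_0>0$ with the following property. If*
$$|u_0|_{H^s}+|\langle x\rangle^su_0|_2\le\varepsilon\le\varepsilon_0,$$
*then the solution of (1.2) with initial data $u_0$ belongs to $\mathcal C([0,\varepsilon^{-N}];H^s(\mathbb R))$. On this interval,*
$$\big|\,|u(t)|_{H^\alpha}^2-|u_0|_{H^\alpha}^2\big|\le\varepsilon^{2+\theta},\tag{1.3}$$
$$\sup_{x\le y_0t}|u(t,x)|\le\varepsilon^{1-\nu}\langle t\rangle^{-1/2}.\tag{1.4}$$

The existence statement has a version which is uniform in the shallow water parameter.

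**Corollary 1.2.** *Let $\mu_{\max}>0$ and $N\in\mathbb N^*$. There exist $s$ and $\varepsilon_1>0$ with the following property. If $0<\mu\le\mu_{\max}$, $0<\varepsilon\le\varepsilon_1\mu^{1/4}$ and $|u_0|_{H^s}+|\langle x\rangle^su_0|_2\le1$, then the solution of (1.1) exists in $H^s$ up to time $\sqrt\mu\,(\mu^{1/4}/\varepsilon)^N$.*

**Remark 1.3.** Negative times follow from the symmetry $(t,x)\mapsto(-t,-x)$. We claim no decay near $x=t$, where solitary waves may form. We do not prove global existence, which would seem to require a description of the front for all times.

### 1.3 Outline

In Section 2 we set up a bootstrap argument and reduce (1.2) to a resonant equation. In Section 3 we build the barrier and show that all waves, except the longest ones, stay on their rays. In Section 4 we deduce the decay behind the front. In Section 5 we control the high frequencies and conclude. The appendix collects the properties of $\omega$ and the multilinear estimates.

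## 2 From the Whitham equation to a resonant equation

### 2.1 Parameters and notations

We set $T=\varepsilon^{-N}$, $n=200N$, $J=400N$, $\lambda=\varepsilon^{-c}$ and
$$\delta_j=\lambda^{-100^{2J+1-j}}\quad(0\le j\le 2J),\qquad\delta=\delta_0^{100}.$$
Thus $\delta_{j+1}=\delta_j^{1/100}$ and $\delta_{2J}=\lambda^{-100}$. We fix a smooth even function $\psi_0$, nonincreasing on $\mathbb R_+$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We put $\psi=\psi_0^3$.

**Notations 2.1.**

* $A\lessapprox B$ means $A\le C'\lambda^CB$, where $C'$ is independent of $\varepsilon$ and *$C$ depends only on $N$ and $\alpha$*.
* A symbol $a(\xi_1,\dots,\xi_q)$ is *admissible* if it is supported in $|\xi_i|\le\lambda^C$ and $|\partial^la|\le C_l\lambda^{C(1+|l|)}$ for all $l$. The associated multilinear Fourier multiplier is an *admissible form*.
* Finitely many types of admissible symbols will occur. We fix $R=\lambda^{C_0}\ge\delta^{-10}$, with $C_0=C_0(N,\alpha)$, so that all their kernels decay rapidly at a scale at most $R/\lambda$.
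* Let $\varphi(x)=c_pR^{-1}\langle x/R\rangle^{-p}$, with $p$ even and $\int\varphi=1$. We define $\mathsf m[f]=\varphi*|f|^2$ and
$$\mathsf n[f,g](x)=\iint\varphi(x-x_1)\varphi(x-x_2)\big|(\partial_{x_1}+\partial_{x_2})\big(f(x_1)\bar g(x_2)\big)\big|^2dx_1dx_2 .$$
* A term is *negligible* if it is $O(T^{-100})$ in $L^2$, or in $L^1$ for a density.

The constants are chosen in this order: $c$ small, then $p$ large, then $s$ large, then $\varepsilon_0$ small. Any factor $\lambda^C$ is thus beaten by any fixed positive power of $\varepsilon$. Negligible errors are $O(T^{-150})$ where they arise, which leaves room for time integrations. The localization of the data is used only through the following fact:
$$u_0\text{ is negligible on }|x|\ge R.\tag{2.1}$$

We write $\Phi(\xi_1,\dots,\xi_q)=\sum\omega(\xi_i)-\omega(\sum\xi_i)$ and $\tilde v(\xi,\xi')=\frac{\omega(\xi)-\omega(\xi')}{\xi-\xi'}$. Let $\pi[f]$ be the bilinear form with symbol $\tilde v$, where $f$ has frequency $\xi$ and $\bar f$ has frequency $-\xi'$. Then
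$$\partial_t|f|^2+\partial_x\pi[f]=2\operatorname{Re}(\bar fPf).$$
In particular, solutions of (1.2) satisfy
$$\partial_t u^2+\partial_x\big(\pi[u]+\tfrac43u^3\big)=0,\tag{2.2}$$
so that $|u(t)|_2\le\varepsilon$.

### 2.2 The normal form

Let $\underline u=\psi(D/\lambda)u$.

**Proposition 2.2.** *There are admissible forms $\mathcal B_q,\mathcal N_q$ of degree $q$, $2\le q\le n$, with real symmetric symbols $b_q$ (even) and $c_q$ (odd), such that the following holds as long as $|u|_{H^s}\le T$. The real function $U=\underline u+\sum\mathcal B_q(\underline u)$ satisfies, up to a negligible term,*
$$PU=-i\sum_{q=2}^n\mathcal N_q(U).\tag{2.3}$$
*Moreover:*

1. *$c_q$ is supported in $|\Phi|\le4\delta$, and $c_2$ vanishes unless one of its arguments is at most $2\delta$ in modulus.*
2. *Up to a negligible term, $u-U$ is a sum of admissible forms in $U$ of degrees $2$ to $n$.*
3. *There is an absolute constant $k_0\in(0,1)$ such that $\gamma(\xi)=3c_3(\xi,-\xi,\xi)$ satisfies $\gamma\omega''\ge1$ on $[\delta_0/2,k_0]$.*

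*Proof.* For $s$ large, $u-\underline u$ is negligible in any fixed Sobolev norm. Hence $P\underline u=-i\mathcal Q(\underline u,\underline u)$ up to a negligible term, where $\mathcal Q$ has symbol $e_2=(\xi_1+\xi_2)\psi(\xi_1/2\lambda)\psi(\xi_2/2\lambda)$.

The terms of degree $q$ in $PU+i\sum\mathcal N_{q'}(U)$ have symbol $i(c_q-\Phi b_q-e_q)$. Here $e_q$ is real, odd, admissible and determined by the lower degrees. We take $b_q=(c_q-e_q)/\Phi$ with
$$c_2=e_2\big[1-(1-\psi(\xi_1/\delta))(1-\psi(\xi_2/\delta))\big],\qquad c_q=\psi(\Phi/\delta)e_q\quad(q\ge3).$$
The symbol $b_2$ is admissible by Proposition A.1. The remaining terms have degree larger than $n$ and are $\lessapprox\varepsilon^{n+1}$. This gives (2.3) and the first point. The second follows by inverting the transformation up to degree $n$.

The symbol $e_3$ is that of $2\mathcal B_2(\underline u,\mathcal Q)-2\mathcal N_2(\underline u,\mathcal B_2)$. For $\delta_0/2\le\xi\le1$ this gives
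$$\gamma(\xi)=4\xi\big[b_2(-\xi,2\xi)-b_2(\xi,-\xi)\big]=\frac{4\xi^2}{2\omega(\xi)-\omega(2\xi)}-\frac{4\xi}{1-v(\xi)}=-\frac4\xi+O(\xi).$$
Since $\omega''=-\xi+O(\xi^3)$, the third point follows. ∎

For $k\in\delta\mathbb Z$ with $\delta_0/4\le k\lesssim\lambda$, we define the *boxes*
$$w_k=\psi\Big(\frac{D-k}{\delta}\Big)U,\qquad\mathsf m_k=\mathsf m[w_k],\qquad\mathsf n_{k,k'}=\mathsf n[w_k,w_{k'}].$$
There are $\lessapprox1$ boxes, and $\mathsf m_k\lessapprox\varepsilon^2$. A frequency is *near* $k$ if it equals $\pm k+O(\delta)$.

Equation (1.2) is locally well-posed in $H^s$, and by approximation we may assume that $u_0$ is a Schwartz function. From now on we work on an interval $[0,T']\subset[0,T]$ on which
$$|u(t)|_{H^s}\le T,\tag{H1}$$
$$\mathsf m_k(t,x)\le\varepsilon\langle t\rangle^{-1}\quad\text{for all }k\ge k_0/2.\tag{H2}$$
Both hold strictly at $t=0$. Existence up to time $T$ follows once both are improved by a factor $1/2$.

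## 3 From the interaction Morawetz identities to the localization on rays

This section establishes Proposition 3.6.

### 3.1 Local conservation laws

For a symbol $f(\xi,\xi')$, let $\rho_f$ be the associated bilinear form in $(U,\bar U)$.

**Lemma 3.1.** *Let $k\ge\delta_0$, and let $f$ be real, symmetric, admissible and supported in $\xi,\xi'=k+O(\delta)$. There are a density $\rho=\rho_f+\rho_3+\rho_4$ and a flux $\pi=\rho_{\tilde vf}+\pi_3+\pi_4$ such that $\partial_t\rho+\partial_x\pi=\mathcal E$ up to a negligible term. They have the following properties.*

1. *$\rho_3,\pi_3$ are admissible forms in $U$ with frequencies $\kappa,\xi_1,-\xi_2$, and $\rho_4,\pi_4$ are admissible forms with frequencies $\xi_1,-\xi_2,\xi_3,-\xi_4$. Here $\kappa=O(\delta)$ and $\xi_i=k+O(\delta)$.*
2. *On the diagonal $\kappa=0$, $\xi_i=\xi$, let $\Delta_q[f]$ be the symbol of $\pi_q-v(\xi)\rho_q$. Then*
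$$\Delta_3[\tilde vf]-v\Delta_3[f]=0,\qquad\Delta_4[\tilde vf]-v\Delta_4[f]=\tfrac12\gamma\omega''f(\xi,\xi).\tag{3.1}$$
3. *$\mathcal E$ is a sum of admissible forms of degree at least $4$, whose frequencies add up to $O(\delta)$. Each has a factor near $k$. In addition, each has either a second factor near $k$, or the inputs of some $\mathcal N_q$ whose output is near $k$.*
4. *A quartic term of $\mathcal E$ is of one of two kinds. Either it has two factors near $k$ and two of frequency $O(\delta)$. Or it pairs a factor near $k$ with $\mathcal N_3$, and one of its four frequencies is farther than $A\delta$ from $\pm k$. Here $A$ is a constant which we may prescribe.*

*Proof.* We differentiate $\rho_f$ using (2.3). With $c=2c_2$, the cubic term has symbol
$$C_3=-i\big[f(\xi_1+\kappa,\xi_2)c(\kappa,\xi_1)-f(\xi_1,\xi_2-\kappa)c(-\kappa,\xi_2)\big].$$
Put $c'(\xi_1,\xi_2,\xi_3)=3c_3(\xi_1,-\xi_2,\xi_3)$. The part of the quartic term with all frequencies near $k$ has symbol
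$$C_4=-i\big[f(\xi_1-\xi_2+\xi_3,\xi_4)c'(\xi_1,\xi_2,\xi_3)-f(\xi_3,\xi_2-\xi_1+\xi_4)c'(\xi_2,\xi_1,\xi_4)\big].$$
We symmetrize $C_4$ in $\xi_1\leftrightarrow\xi_3$ and in $\xi_2\leftrightarrow\xi_4$, and multiply it by $\prod\psi((\xi_i-k)/A\delta)$.

Let $\xi_0$ be the sum of the signed frequencies, and $\Omega_q$ the sum of the corresponding values of $\omega$. We solve
$$C_q-i\Omega_q\rho_q+i\xi_0\pi_q=0.\tag{3.2}$$
It suffices to check that $C_q/\Omega_q$ is admissible on the hyperplane $\xi_0=0$. We then extend this quotient and define $\pi_q$ by dividing by $\xi_0$.

On the hyperplane, $\Omega_3$ is $\kappa$ times a function of modulus $\gtrsim\delta_0^2$, and $C_3$ vanishes at $\kappa=0$. Likewise, $\Omega_4$ is $(\xi_1-\xi_2)(\xi_1-\xi_4)$ times an average of $\omega''$. The symmetrized $C_4$ vanishes at $\xi_1=\xi_2$, because the two terms in the bracket then coincide. By symmetry it also vanishes at $\xi_1=\xi_4$. Both divisions are therefore possible.

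The error $\mathcal E$ consists of the other terms of $\partial_t\rho_f$ and of the nonlinear terms of $\partial_t(\rho_3+\rho_4)$. This gives points 3 and 4.

Differentiating (3.2) on the diagonal gives
$$\Delta_3[f]=i\partial_{\xi_1}C_3=f\,\partial_\xi c(0,\xi),\qquad\Delta_4[f]=\tfrac i2(\partial_{\xi_1}+\partial_{\xi_3})C_4 .$$
The first formula proves the first identity of (3.1). For the second, the derivative $\partial_{\xi_1}+\partial_{\xi_3}$ on the diagonal is not affected by the symmetrization. Before symmetrization, and to first order near the diagonal,
$$C_4[\tilde vf]-v(\xi)C_4[f]=-if\gamma\omega''(\xi_1-\xi_2).$$
The identity follows. ∎

### 3.2 A hierarchy of norms

For $0\le j\le2J$, let $V_j=\psi(D/\delta_j)U$ and $\ell_j(t)=\delta_jt+R^{j+2}$. We define the weights
$$\chi_{j,k}=1\quad(j\le J),\qquad\chi_{j,k}=1-\psi\Big(\frac{x-v(k)t}{\ell_j(t)}\Big)\quad(j>J).$$
With sums taken over $k\ge\delta_j^{1/4}$, we set
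$$\sigma_j=\sum_k\chi_{j,k}\Big(\mathsf m_k^3+\sum_{k'\ge\delta_j/4}\mathsf n_{k,k'}\Big),\qquad\beta_j=\sum_k\chi_{j,k}\,\mathsf m_k\,\mathsf m[V_j],$$
$$S_j=\iint\sigma_j\,dxdt,\qquad B_j=\iint\beta_j\,dxdt,\qquad M_j=\sum_k\sup_t\int\chi_{j,k}\mathsf m_k\,dx.$$
The first $J$ levels move up in frequency. The last $J$ levels also move away from the rays $x=v(k)t$.

**Definition 3.2.** At level $j$, a box $k$ is *exposed* at $(t,x)$ if $k\ge2\delta_j^{1/4}$ and, when $j>J$, also $|x-v(k)t|\ge4\ell_j(t)$.

If $k$ is exposed, then $\chi_{j,k'}(t,x)=1$ for every $k'$ near $k$. We split each factor of a multilinear form into $V_j$ and the boxes $k\ge\delta_j/4$. Two factors are *separated* if one of them is $V_j$, or if their boxes are at distance at least $5\delta$. By Proposition A.2, if an exposed factor is separated from another factor, then the product of their sizes $\mathsf m$ is $\lessapprox\sigma_j+\beta_j$.

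**Lemma 3.3.** *Consider $q\ge5$ factors whose frequencies can add up to $O(\delta)$, two of which are exposed. The product of their sizes $\mathsf m^{1/2}$ is $\lessapprox\sigma_j+\sqrt{\sigma_j\beta_j}+\varepsilon\beta_j$.*

*Proof.* We count the other factors that are separated from both exposed ones.

If there are at least two, we form two separated pairs and bound one remaining factor by $\varepsilon$.

If there is exactly one, we form one separated pair. At least three factors remain, each near an exposed box, and their product is $\lessapprox\sigma_j^{1/2}$.

If there is none and $q\ge6$, the product is $\lessapprox\sigma_j$. If there is none and $q=5$, the two exposed boxes are separated from each other, because five frequencies near one box cannot add up to $O(\delta)$. The product is again $\lessapprox\sigma_j$. ∎

**Lemma 3.4.** *The error of Lemma 3.1 satisfies $|\mathcal E(t,x)|\lessapprox\sigma_j+\beta_j$ in each of the following cases:*

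* *$j\le J$ and $k\ge\delta_{j+1}/4$;*
* *$J<j<2J$, $k\ge\delta_{j+1}^{1/4}$ and $|x-v(k)t|\ge\ell_{j+1}/2$.*

*Proof.* In both cases the boxes near $k$ are exposed. We first show that every term of $\mathcal E$ has two exposed factors. It is enough to show that if the output of $\mathcal N_q$ is near $k$, then one of its inputs is exposed. For $j\le J$ this holds because one input has frequency at least $k/2n$.

Let $j>J$, set $\varrho=\delta_j^{1/10}$, and suppose that no input is exposed. Since $k\gg\varrho$, some input box $k_*$ exceeds $\varrho$. It satisfies $|x-v(k_*)t|<4\ell_j$. Comparing with $|x-v(k)t|\ge\ell_{j+1}/2$ forces $t\ge R^{j+3}/10$, and hence $\ell_j\le2\delta_jt$.

Every input box $k_i>\varrho$ therefore satisfies $|v(k_i)-x/t|\le8\delta_j$. By (A.1), this gives $|k_i-k_*|\lesssim\varrho$. So all inputs are within $O(\varrho)$ of $\{0,\pm k_*\}$. The output is then $lk_*+O(\varrho)$ for some $l\in\mathbb Z$, and the resonance condition gives $\omega(lk_*)-l\omega(k_*)=O(\varrho)$.

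If $l=0$ then $k\lesssim\varrho$. If $|l|\ge2$ then $k\lesssim\varrho^{1/3}$ by (A.3). Both contradict $k\ge\delta_{j+1}^{1/4}$. If $|l|=1$ then $|v(k)-x/t|\lesssim\varrho\ll\delta_{j+1}$, which is also a contradiction.

Lemma 3.3 now bounds the terms of degree at least $5$. The quartic terms of the first kind are $\lessapprox\beta_j$.

A quartic term of the second kind is $\lessapprox\sigma_j+\beta_j$ if its two exposed factors can be matched with the other two so as to form two separated pairs. If they cannot, three factors are near one exposed box $k_*$. The fourth is then near $k_*$ or near $3k_*$. The first possibility is excluded when $A$ is large. The second is excluded by the resonance condition and (A.3). ∎

### 3.3 One step of the iteration

**Proposition 3.5.** *Let $0\le j<2J$ and $G_j=S_i+B_i$, where $i=\min(j,J)$. Up to negligible terms,*
$$M_{j+1}\lessapprox\varepsilon M_j+S_j+B_j\qquad\text{if }j\ge J,\tag{3.3}$$
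$$S_{j+1}\lessapprox(\varepsilon^2+G_j)M_j+\varepsilon(S_j+B_j),\tag{3.4}$$
$$B_{j+1}\lessapprox(\varepsilon^2+G_j)M_j+S_j+\sqrt{S_jB_j}+\varepsilon B_j.\tag{3.5}$$

*Proof.* Fix $k\ge\delta_{j+1}^{1/4}$ and $\chi=\chi_{j+1,k}$. Let $\psi_k(\xi)=\psi((\xi-k)/2\delta)$ and $W_k=\psi_k(D)U$. The sizes of $W_k$ dominate those of $w_k$. We apply Lemma 3.1 to $f=\psi_k\otimes\psi_k$ and to $\tilde vf$, and convolve the results with $\varphi$. This gives two pairs $(\rho^0,\pi^0)$ and $(\rho^1,\pi^1)$.

Lemma 3.4 applies within distance $\lambda R$ of the support of $\chi$, and $\varphi$ is negligible beyond that distance. We also have $|\chi_t|+|\chi_x|\lessapprox\langle t\rangle^{-1}$. Consider a term of degree at least $4$ with two factors near $k$ and a derivative on $\chi$. Its space-time integral is $\lessapprox\varepsilon^2M_j$. In (3.4) and (3.5) we may therefore integrate by parts, and move convolutions with $\varphi$, as if $\chi$ were constant.

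**Step 1: the mass.** We have $\chi_t+v(k)\chi_x\le-\delta_{j+1}|\chi_x|$. By Proposition A.2(4), the quadratic part of $\chi_t\rho^0+\chi_x\pi^0$ is at most $(C\delta-\delta_{j+1})|\chi_x|\mathsf m[W_k]\le0$. The corrections of degree $3$ and $4$ contribute $\lessapprox\varepsilon M_j$. The error $\mathcal E$ contributes $\lessapprox S_j+B_j$. For $j\ge J$, the initial value of $\int\chi\rho^0$ is negligible by (2.1). This proves (3.3).

**Step 2: two boxes.** Let $k'\ge\delta_{j+1}/4$, and denote its densities and fluxes with primes. We set
$$I=\iint_{x<x'}\chi(x)\big[\rho^1(x)\rho'^0(x')-\rho^0(x)\rho'^1(x')\big]dxdx'.$$
Then $|I|\lessapprox\varepsilon^2M_j$. The main part of $-I'(t)$ is $\int\chi Q\,dx$, where
$$Q=\pi^1\rho'^0+\rho^0\pi'^1-\rho^1\pi'^0-\pi^0\rho'^1 .$$
By Lemma 3.4, the errors $\mathcal E$ of the box $k$ contribute $\lessapprox\varepsilon^2(S_j+B_j)$. Those of the box $k'$, estimated at level $\min(j,J)$, contribute $\lessapprox M_jG_j$. Hence $|\iint\chi Q|$ is bounded by the right-hand side of (3.4).

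*The quartic part of $Q$.* Apart from the cutoffs and the convolutions, its symbol is $(\tilde v(\xi_1,\xi_2)-\tilde v(\xi_3,\xi_4))^2$. Modulo a multiple of $\xi_0$, which gives a derivative in $x$, this equals
$$(\xi_1-\xi_4)(\xi_2-\xi_3)\,g^2,\qquad g=\int_0^1\!\!\int_0^1\omega''\big(\xi_3+\tau(\xi_2-\xi_3)+\tau'(\xi_1-\xi_2)\big)d\tau d\tau'.$$
On the boxes, $g=g_0+O(\delta)$, where $g_0$ is a constant with $|g_0|\gtrsim\delta_0$, and the derivatives of $g$ are bounded. The constant $g_0^2$ produces exactly $g_0^2\,\mathsf n[W_k,W_{k'}]$. The localized symbol $g^2-g_0^2$ has a kernel of $L^1$ norm $O(\delta)$ at scale $1/\delta\ll R$. By the Cauchy–Schwarz inequality it produces $O(\delta)\,\mathsf n[W_k,W_{k'}]$. The quartic part thus controls $\iint\chi\,\mathsf n_{k,k'}$.

*The higher order part, when $k'$ is not near $k$.* If $|k-k'|$ exceeds a large multiple of $\delta$, every such term is $\lessapprox\varepsilon\,\mathsf m_{k_1}\mathsf m_{k_2}$, where $k_1$ is near $k$ and $k_2$ is separated from $k_1$. It contributes $\lessapprox\varepsilon S_j$.

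*The higher order part, when $k'$ is near $k$.* All the boxes involved are exposed. A correction $F$ of degree $3$ or $4$ satisfies $|F|^2\lessapprox\varepsilon^2(\sigma_j+\beta_j)$. Products of two corrections are therefore acceptable in (3.4).

A quadratic density or flux $H$ satisfies $|\partial_xH|^2\lessapprox\sigma_j$. Moreover $\varphi*\varphi*H-H=h*\partial_xH$ with $|h|\lessapprox\langle x/R\rangle^{1-p}$. By the Cauchy–Schwarz inequality, we may drop the convolutions in the products $(\varphi*F)(\varphi*H)$ at a cost $\lessapprox\varepsilon(S_j+B_j)$. An admissible quintic form and an admissible sextic form remain. By (3.1), their symbols on the diagonal are
$$0\qquad\text{and}\qquad\gamma\omega''\psi_k^2\psi_{k'}^2 .$$

A symbol which vanishes on the diagonal is a combination, with admissible coefficients, of $\xi_0$ and of the differences $\xi_i-\xi_{i+1}$. This includes the quintic case, where $\kappa=\xi_0-(\xi_1-\xi_2)-(\xi_3-\xi_4)$. By Proposition A.2(1), a term carrying such a difference is $\lessapprox\sigma_j^{1/2}\cdot\varepsilon(\sigma_j+\beta_j)^{1/2}$. So only the diagonal value of the sextic symbol matters.

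If $k<3k_0/4$, Proposition 2.2(3) shows that $a=(\gamma\omega''\psi_k^2\psi_{k'}^2)^{1/6}$ is admissible; recall that $\psi=\psi_0^3$. We may replace the sextic form by $|a(D)U|^6\ge0$. For $k'=k$ we have $a\ge1$ on the spectrum of $w_k$, so this term controls $\iint\chi\,\mathsf m_k^3$.

If $k\ge3k_0/4$, then (H2) bounds both the sextic form and $\iint\chi\,\mathsf m_k^3$ by
$$\lambda^CM_j\int\varepsilon^2\langle t\rangle^{-2}dt\lessapprox\varepsilon^2M_j .$$
Summing over $k$ and $k'$ proves (3.4).

**Step 3: a box and the long waves.** We start from the law (2.2) for $\underline u$, expressed in terms of $U$. We subtract twice the law of Lemma 3.1 for the symbol $\psi((\xi-k)/20\delta)\psi((\xi'-k)/20\delta)$, and convolve with $\varphi$. Call the resulting pair $(\rho^\flat,\pi^\flat)$. Since $\hat\varphi$ decays exponentially at scale $1/R$, we may restrict all its terms to total frequency $O(\delta)$.

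We differentiate $\iint_{x<x'}\chi(x)\rho^0(x)\rho^\flat(x')\,dxdx'$. As in Step 2, we obtain
$$\Big|\iint\chi\,(\rho^0\pi^\flat-\pi^0\rho^\flat)\Big|\lessapprox(\varepsilon^2+G_j)M_j+\varepsilon^2(S_j+B_j).$$
The quadratic parts of $\rho^\flat$ and $\pi^\flat$ are $\mathsf m[V_{j+1}]$ and $\varphi*\pi[V_{j+1}]$, plus forms in boxes separated from those of $W_k$. The latter forms contribute $\lessapprox S_j$. By Proposition A.2(4), the former give
$$\big(1-v(k)+O(\delta_{j+1})\big)\,\mathsf m[W_k]\,\mathsf m[V_{j+1}],\qquad\text{where }1-v(k)\gtrsim\delta_{j+1}^{1/2}.$$
All the other terms have degree at least $5$ and two exposed factors. We move the convolution onto a quadratic factor, bounding surplus factors by $\varepsilon$ when both sides are corrections, and use $\varphi*\mathsf m\lesssim\mathsf m$. Lemma 3.3 then applies and gives (3.5). ∎

### 3.4 The barrier

Let $t_*=\lambda^{100}R^{2J+2}$, so that $t_*\lessapprox1$.

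**Proposition 3.6.** *We have $S_J+B_J\le\varepsilon^3$. Moreover, for $t\ge t_*$ and $k\ge\lambda^{-25}$, the box $w_k$ is $O(T^{-30})$ in $L^2\cap L^\infty$ outside the set $|x/t-v(k)|\le4\lambda^{-100}$.*

*Proof.* Let $X_j=S_j+\varepsilon^{1/2}B_j$. Trivially $X_0\lessapprox T$, and $M_j\lessapprox\varepsilon^2$ for all $j$. For $j<J$, (3.4) and (3.5) give
$$X_{j+1}\lessapprox\varepsilon^4+\varepsilon^{1/4}X_j .$$
Each step gains a factor $\varepsilon^{1/5}$, and $\varepsilon^{J/5}=T^{-80}$. Hence $X_J\lessapprox\varepsilon^4$, which gives the first assertion.

For $j\ge J$ we now have $G_j\le\varepsilon^3$. By (3.3)–(3.5), the quantity $Y_j=X_j+\varepsilon M_j$ satisfies $Y_{j+1}\le\varepsilon^{1/5}Y_j$ up to a negligible term. Thus $M_{2J}\le T^{-70}$. Since $\ell_{2J}\le2\lambda^{-100}t$ for $t\ge t_*$, the second assertion follows. ∎

## 4 From the localization on rays to the decay behind the front

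Here we improve (H2) and prove (1.4). For $t\le t_*$ both follow from $|U|\lessapprox\varepsilon$, so we take $t\ge t_*$. In this section *negligible* means $O(T^{-20})$.

We fix $k_1\le k_0/10$ with $v(4k_1)>y_0$. We set
$$V=\psi(\lambda^{25}D)U,\qquad w=\mathbf 1_{D>0}\big(1-\psi(4D/k_1)\big)U,\qquad L=x-tv(D).$$
The operator $L$ commutes with $P$.

### 4.1 The equations behind the front

There is $\Lambda\lessapprox1$ such that $U$ is negligible for $x\le-\Lambda t$. To see this, test the law (2.2) for $\underline u$ against $\int_{x+\Lambda't+R^2}^\infty\varphi$. By Proposition A.2(1), the flux is dominated when $\Lambda'$ is a large power of $\lambda$. We conclude with (2.1).

**Lemma 4.1.** *In the region $x\le v(k_1)t$, up to negligible terms, $U=V+w+\bar w$ and*
$$Pw=\sum_{l+l'\ge1}\mathcal M_{l,l'}(w^{l+1},\bar w^{l},V^{l'}),\qquad PV=\sum_{l+l'\ge2}\mathcal M'_{l,l'}(w^l,\bar w^l,V^{l'}).\tag{4.1}$$
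*The forms are admissible, and the exponents count the factors.*

*If moreover $x\ge-2\Lambda t$, then $P(Lw)$ and $tP\partial_xV$ are sums of terms of the same respective types, each with one distinguished factor. This factor is either a $w$ or $\bar w$, possibly replaced by $Lw$ or $\overline{Lw}$, or it is a $V$ replaced by $t\partial_xV$.*

*Proof.* By Proposition 3.6, the boxes $k\ge\lambda^{-25}$ that matter near a point of this region lie within $\lambda^{-90}$ of a single $k_*\ge0.9k_1$. The output of a term of (2.3) is thus $l''k_*+O(\lambda^{-25})$ for some integer $l''$. The resonance condition and (A.3) force $|l''|\le1$. The term $w\bar w$ is absent from $PV$ by Proposition 2.2(1). This gives (4.1).

Multiplication by $x$ can be moved onto any input of an admissible form, at the cost of another admissible form. The same holds for $L$, except for a term with the extra symbol $t(v(\xi)-v(\xi_*))$. Here $\xi$ is the output frequency and $\xi_*$ is the frequency of the chosen factor $w$.

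In (4.1), group the other factors $w,\bar w$ into pairs with frequencies $\xi_i,-\xi_i'$. Denote by $\kappa_i$ the frequencies of the factors $V$. Then $v(\xi)-v(\xi_*)$ is an admissible combination of the $\kappa_i$ and of the $\xi_i-\xi_i'$. The same is true of the output frequency in the equation for $V$.

A factor $t\kappa_i$ gives $t\partial_xV$. By (A.1), $t(\xi_i-\xi_i')$ is an admissible multiple of $t(v(\xi_i)-v(\xi_i'))$. We substitute $tv(D)w=xw-Lw$ in both factors of the pair. The two terms containing $x$ cancel up to an admissible form. ∎

### 4.2 An energy estimate with a moving boundary

We define
$$\Gamma(t)=t\big(v(2k_1)-\lambda^{-1}\log t\big),\qquad a=\frac1{1+e^{(x-\Gamma)/R}},\qquad h=\min\Big(1,\frac1{ta^2}\Big),\qquad d=t-x.$$
Then $v(3k_1)<\Gamma/t\le v(2k_1)$ and $\Gamma'=\Gamma/t-1/\lambda$. The boundary is thus slower than the waves that meet it.

Let $\zeta(x/t)$ be a cutoff equal to $1$ for $-\Lambda\le x/t\le v(3k_1/2)$ and supported in $-2\Lambda\le x/t\le v(k_1)$. Its derivatives produce only negligible terms, since $U$ is negligible on the left and $a$ is negligible on the right. We set
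$$E=\int\zeta e\,dx,\qquad e=a\big(|w|^2+|Lw|^2\big)+\big(ad^2+a^3d^3\big)|\partial_xV|^2 .$$
On the support of $\zeta$, the last term of $e$ is comparable to $(a/h)|t\partial_xV|^2$, up to factors $\lambda^C$.

**Proposition 4.2.** *For $t\ge t_*$ we have $E(t)\lessapprox\varepsilon^2$.*

*Proof.* Since $t_*\lessapprox1$, we have $E(t_*)\lessapprox\varepsilon^2$. By continuity we may assume $E\le\varepsilon$.

*Pointwise bounds.* As in Lemma 4.1, $t\partial_x|w|^2$ is a sum of admissible bilinear forms with one factor $w$ and one factor $w$ or $Lw$, up to conjugation. We integrate $\partial_x|w|^2$ and $\partial_xV$ from $-\Lambda t$, using that $a$ decreases in $x$. For $x\le\Gamma+\lambda R$ we get, up to negligible terms,
$$|w|^2\lessapprox\frac E{ta},\qquad|V|\lessapprox\frac{E^{1/2}}{ta^{3/2}}.\tag{4.2}$$
We also have $|w|+|V|\lessapprox\varepsilon$, and $h=1$ for $x\ge\Gamma+\lambda R$. Therefore, everywhere,
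$$|w|^2\lessapprox\varepsilon h,\qquad|V|\lessapprox\varepsilon^{1/2}h .$$

*Nonlinear terms.* Let $W$ stand for $w$ or $Lw$. Let $[\,\cdot\,]$ denote the $L^2$ norm on $[x-R,x+R]$, summed over both choices of $W$. Lemma 4.1 gives
$$|PW|\lessapprox\varepsilon^{1/2}\big(h[W]+h^{1/2}[t\partial_xV]\big),\qquad|tP\partial_xV|\lessapprox\varepsilon^{1/2}\big(h[t\partial_xV]+h^{3/2}[W]\big).$$
The weights vary by bounded factors on intervals of length $R$. So these terms contribute $\lessapprox\varepsilon^{1/2}\int\zeta he$ to $E'$.

*Linear terms.* The function $|a_x|=a(1-a)/R$ is negligible outside the layer $|x-\Gamma|\le\lambda R$. In this layer, Proposition 3.6 lets us replace $W$ by a function whose spectrum is an interval of length $O(\lambda^{-100})$ on which $v=\Gamma/t+O(\lambda^{-100})$. By Proposition A.2(4), up to a negligible term,
$$\int\zeta\big(a_t|W|^2+a_x\pi[W]\big)\le-\frac1{2\lambda R}\int\zeta(1-a)\,a|W|^2 .$$
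For $\partial_xV$ the velocity is $1+O(\lambda^{-25})$. If $g$ is one of its weights $ad^2$ or $a^3d^3$, then
$$g_t+g_x\le-(1-\Gamma')\frac{1-a}R\,g,\qquad|g_x|\lesssim\Big(\frac{1-a}R+\frac1t\Big)g .$$

*Conclusion.* Altogether, up to a negligible term,
$$E'\le-\frac1{2\lambda R}\int\zeta(1-a)e+\frac{C\lambda^{-25}}tE+\lambda^C\varepsilon^{1/2}\int\zeta he .$$
Since $h\le4/t+2(1-a)$, the last term is absorbed by the first two. As $\log T\ll\lambda^{25}$, Grönwall's lemma gives $E\lessapprox\varepsilon^2$. ∎

For $x\le v(3k_1)t$ we have $a\ge1/2$, so (4.2) gives $|U|\lessapprox\varepsilon t^{-1/2}$. With Proposition 2.2(2), this proves (1.4) when $c$ is small.

A box $k\ge k_0/2\ge5k_1$ is negligible for $x\ge v(4k_1)t$, by Proposition 3.6. Hence $\mathsf m_k\lessapprox\varepsilon^2\langle t\rangle^{-1}$ everywhere, and (H2) is improved.

## 5 High frequencies and end of the proof

### 5.1 A weighted modified energy

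It remains to improve (H1). In this subsection the constants may depend on $s$, but not on $\lambda$.

**Proposition 5.1.** *Under (H1) and (H2), we have $|u(t)|_{H^s}\le T/2$.*

*Proof.* Let $r$ be a large absolute integer, and split $u=u_{\rm lo}+u_{\rm hi}$ with $u_{\rm lo}=\psi(D/n)u$. In Proposition 2.2(2), an output of frequency at least $n$ needs an input of frequency at least $1$. Therefore (H1) and (H2) give
$$|u|_{H^{r+3}}\le\varepsilon^{1/2},\qquad|u_{\rm hi}|_{W^{r+3,\infty}}\le\varepsilon^{1/4}\langle t\rangle^{-1/2}.$$

**The weight.** Let $\phi=\langle x/R_0\rangle^{-2}$, with $R_0$ a large constant, and let $\mathsf M=\phi*\sum_{i\le r}|\partial_x^iu|^2$. We claim that, for some $c_0>0$,
$$\phi*\big(\pi[u]+\tfrac43u^3\big)\ge c_0\mathsf M-C\varepsilon^{1/2}\langle t\rangle^{-1}.\tag{5.1}$$
On the spectrum of $u_{\rm lo}$ we have $v\ge2v_0$ for some $v_0>0$. So we can write there
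$$\tilde v(\xi,\xi')=v_0+\sqrt{v(\xi)-v_0}\,\sqrt{v(\xi')-v_0}+(\xi-\xi')\times\text{smooth}.$$
Since $|\phi'|\lesssim\phi/R_0$, this gives $\phi*\pi[u_{\rm lo}]\ge\frac{v_0}2\,\phi*u_{\rm lo}^2$. Also $\mathsf M\lesssim\phi*u_{\rm lo}^2+\varepsilon^{1/2}\langle t\rangle^{-1}$. The terms containing $u_{\rm hi}$ are handled by Young's inequality, and the cubic term is $O(\varepsilon^{1/2}\mathsf M)$. This proves (5.1).

For a large constant $K$ we set
$$g=K\int_{-\infty}^x\phi*u^2,\qquad f=e^g\langle D\rangle^su .$$
Then $g=O(\varepsilon^2)$ and $|f|_{H^{-s}}\lesssim\varepsilon$. By (2.2) and (5.1), $g_t\le-c_0K\mathsf M+CK\varepsilon^{1/2}\langle t\rangle^{-1}$.

**The calculus.** Let $S(\mathsf M^i,l)$ be the class of symbols with $|\partial_x^{l_1}\partial_\xi^{l_2}b|\lesssim\mathsf M^i\langle\xi\rangle^{l-l_2}$ up to a fixed order. The weight $\mathsf M$ is uniformly temperate, since $\mathsf M(x)\lesssim\langle x-x'\rangle^2\mathsf M(x')$. We use the following standard facts [6, §18.5–18.6]. Under composition, weights multiply and orders add. A commutator gains one order. An operator $\mathcal T$ with symbol in $S(\mathsf M,0)$ satisfies $|(\mathcal Tf,f)|\lesssim\int\mathsf Mf^2$. Only a fixed number of seminorms is involved, and this determines $r$.

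We write $\langle D\rangle^s\partial_x(u^2)=\mathcal A\langle D\rangle^su$, where $\mathcal A$ has bilinear symbol
$$2i\,\vartheta(\eta,\xi)\,(\xi+\eta)\langle\xi+\eta\rangle^s\langle\xi\rangle^{-s}.$$
Here $\eta$ is the frequency of the coefficient $u$. The function $\vartheta$ is a smooth function of $\langle\eta\rangle/\langle\xi\rangle$, supported in $\langle\eta\rangle\le2\langle\xi\rangle$, with $\vartheta(\eta,\xi)+\vartheta(\xi,\eta)=1$. Then $\mathcal A\in S(\mathsf M^{1/2},1)$ and $\mathcal S=\mathcal A+\mathcal A^*\in S(\mathsf M^{1/2},0)$. The equation for $f$ is
$$Pf+\mathcal Af=g_tf+\mathcal Rf,\qquad\mathcal R=-e^g\big[i\omega(D)+\mathcal A,e^{-g}\big]\in K\,S(\mathsf M,-\tfrac12)+K\,S(\mathsf M^{3/2},0).$$
Splitting $f$ at a large constant frequency gives
$$|(\mathcal Rf,f)|\le\frac{c_0K}4\int\mathsf Mf^2+C\varepsilon|f|_2 .$$

**The cubic correction.** Let $\mathcal S'=(1-\psi(D))\mathcal S(1-\psi(D))$. Then $|((\mathcal S-\mathcal S')f,f)|\lesssim\varepsilon|f|_2$. The bilinear symbol $\varsigma(\eta,\xi)$ of $\mathcal S'$ vanishes at $\eta=0$. The quotient $\varsigma/\eta$ has order $0$ in $\xi$, with a polynomial loss in $\eta$ whose degree is independent of $s$.

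On the support of $\varsigma$ we have $|\Phi(\eta,\xi)/\eta|\gtrsim\langle\eta\rangle^{-5/2}$. For $|\xi|\lesssim\langle\eta\rangle$ this follows from (A.2). For $|\xi|\gg\langle\eta\rangle$ it follows from $\Phi/\eta=\omega(\eta)/\eta-\tilde v(\xi+\eta,\xi)$. So the symbol $i\varsigma/\Phi$ defines a symmetric operator $\mathcal B=\mathcal B(u)\in S(\mathsf M^{1/2},0)$.

Consider $\mathcal H=|f|_2^2+(\mathcal Bf,f)$, which is equivalent to $|f|_2^2$. By construction, the linear flow in the second term cancels the contribution $-(\mathcal S'f,f)$ of the first. The other terms in the derivative of $(\mathcal Bf,f)$ come from:

* $\mathcal B(\partial_xu^2)$ and $[\mathcal B,\mathcal A]+\mathcal S\mathcal B$, which lie in $S(\mathsf M,0)$ with bounds independent of $K$;
* $\mathcal B(g_t+\mathcal R)$, which lies in $K\varepsilon^{1/2}S(\mathsf M,0)$.

For $K$ large and then $\varepsilon$ small, the term $2\int g_tf^2$ absorbs all of them. We obtain
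$$\mathcal H'\le C\varepsilon^{1/2}\langle t\rangle^{-1}|f|_2^2+C\varepsilon|f|_2 .$$
By (H1), this gives $\mathcal H\le C\varepsilon^2+C(\varepsilon^{1/2}\log T+\varepsilon)T^2\le T^2/16$. ∎

### 5.2 Proof of the main results

*Proof of Theorem 1.1.* Sections 4 and 5.1 close the bootstrap argument. The solution therefore exists up to time $T$ and satisfies (1.4).

Let $F(\xi)=\langle\xi\rangle^{2\alpha}-1$. The $L^2$ norm is conserved, and $\int F|\hat u|^2$ differs from $\int F|\hat U|^2$ by $\lessapprox\varepsilon^3$. The frequencies $|\xi|\le2\delta_{J+1}$ contribute $O(\delta_{J+1}^2\varepsilon^2)$ to the latter integral. The rest is a sum of $\lessapprox1$ quantities $\int\rho_f\,dx$, with $k\ge\delta_{J+1}/4$. By Lemma 3.1, Lemma 3.4 at level $J$ and Proposition 3.6, each of them varies by $\lessapprox\varepsilon^3$. This proves (1.3) with $\theta=c$. ∎

*Proof of Corollary 1.2.* The function $\frac{3\varepsilon}4u(\sqrt\mu\,t,\sqrt\mu\,x)$ solves (1.2). Its initial data have $H^s$ norm at most $\varepsilon'=C\varepsilon\mu^{-1/4}$. We run the above argument with $\varepsilon'$ and $N+1$.

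If $\sqrt\mu\ge\delta/\lambda$, the rescaled data satisfy (2.1), and the proof is unchanged.

If $\sqrt\mu<\delta/\lambda$, their Fourier transform is negligible on $|\xi|\ge\delta$. We then take $\chi_{j,k}=1$ at all levels and drop the spatial condition in Definition 3.2. The first case of Lemma 3.4 applies at every level. Estimate (3.3) still holds, because the initial masses are negligible. The iteration of Proposition 3.6 gives $M_{2J}\le T^{-70}$, which improves (H2) directly. Proposition 5.1 then concludes the proof. ∎

## A Technical tools

**Proposition A.1** (Dispersion relation). *The function $\omega$ is a smooth odd symbol of order $1/2$, with $\omega=\xi-\xi^3/6+O(\xi^5)$ near $0$. For $\xi>0$,*
$$-\omega''(\xi)\simeq\xi\langle\xi\rangle^{-5/2},\tag{A.1}$$
*so that $v$ decreases from $1$ to $0$ on $\mathbb R_+$. Moreover,*
$$\Phi(\xi_1,\xi_2)=\xi_1\xi_2(\xi_1+\xi_2)\,g(\xi_1,\xi_2),\qquad g\gtrsim\langle(\xi_1,\xi_2)\rangle^{-5/2},\tag{A.2}$$
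*where $g$ is smooth with bounded derivatives. For $k>0$ and every integer $l\ge2$,*
$$l\omega(k)-\omega(lk)\gtrsim\min(k^3,1).\tag{A.3}$$

*Proof.* For $\xi>0$ a direct computation gives
$$-4\omega^3\omega''=(\tanh\xi-\xi\operatorname{sech}^2\xi)^2+4\xi^2\tanh^2\xi\,\operatorname{sech}^2\xi>0 .$$
Together with the expansions at $0$ and at infinity, this proves (A.1).

Next, $\Phi=-\xi_1\xi_2\int_0^1\!\int_0^1\omega''(\tau\xi_1+\tau'\xi_2)\,d\tau d\tau'$, and the integral vanishes on $\xi_1+\xi_2=0$. This gives the factorization, and the lower bound when $\xi_1,\xi_2>0$. The other cases follow because $g$ is even and symmetric in $(\xi_1,\xi_2,-\xi_1-\xi_2)$.

Finally, $l\omega(k)-\omega(lk)=\sum_{i=1}^{l-1}\Phi(k,ik)\ge\Phi(k,k)$, which gives (A.3). ∎

**Proposition A.2** (Local multilinear estimates). *Let all functions have spectrum in $|\xi|\lessapprox1$, and let $\mathcal M$, $a$, $a'$ be admissible.*

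1. *We have $|\mathcal M(f_1,\bar f_2,f_3,\dots)|\lessapprox\prod\mathsf m[f_i]^{1/2}$ pointwise. If the symbol is multiplied by $\xi_1-\xi_2$, where $\xi_1$ and $-\xi_2$ are the frequencies of $f_1$ and $\bar f_2$, then $\mathsf m[f_1]\mathsf m[f_2]$ may be replaced by $\mathsf n[f_1,f_2]$. Up to a negligible term, $\mathcal M$ depends only on the values of its polynomially bounded inputs within distance $R$.*
2. *We have $\varphi*\mathsf m[f]\lesssim\mathsf m[f]$, $\ \mathsf m[a(D)f]\lessapprox\mathsf m[f]$, and $\mathsf n[a(D)f,a'(D)g]\lessapprox\mathsf n[f,g]\lessapprox\mathsf m[f]\mathsf m[g]$.*
3. *If the spectra of $f$ and $g$ are at distance at least $\delta$, then $\mathsf m[f]\mathsf m[g]\lessapprox\mathsf n[f,g]$.*
4. *Suppose that the spectrum of $f$ lies in $|\xi-k|\le\ell$, with $\delta\le\ell\le1$. Then $\pi[f]-v(k)|f|^2$ is a bilinear form in $(f,\bar f)$ whose kernel has $L^1$ norm $O(\ell)$ and decays rapidly at scale $1/\ell$. In particular, $|\varphi*\pi[f]-v(k)\mathsf m[f]|\lesssim\ell\,\mathsf m[f]$.*

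*Proof.* The kernel of an admissible form is $\lessapprox\prod\langle\lambda z_i/R\rangle^{-l}$ for every $l$. Moreover $\varphi(x+z)\lesssim\langle z/R\rangle^p\varphi(x)$ and $\varphi*\varphi\lesssim\varphi$. Writing $f$ as its convolution with an admissible kernel gives
$$|f(x+z)|^2\lessapprox\langle z/R\rangle^p\,\mathsf m[f](x).$$
The same argument in two variables bounds $(\partial_{x_1}+\partial_{x_2})(f\otimes\bar g)$ in terms of $\mathsf n[f,g]$. Points 1 and 2 follow.

In point 3, we recover $f\otimes\bar g$ from its derivative by an admissible multiplier equal to $1/i(\xi_1-\xi_2)$ on the spectrum.

In point 4, we use the symbol $(\tilde v(\xi,\xi')-v(k))\,\psi((\xi-k)/\ell)\,\psi((\xi'-k)/\ell)$. Its derivatives of order $l$ are $O(\ell^{1-l})$. ∎
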